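\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for the inhomogeneous NLS]
{Soliton resolution for the radial, energy-critical inhomogeneous
Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the focusing, energy-critical Schr\"odinger equation on $\R^3$ with
coefficient $|x|^{-b}$, the known classification results require the energy
to be at most that of the ground state $W$. We remove the restriction on the
energy for radial solutions when $b$ belongs to an interval $(b_0,2)$, and
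when $b=1$. Every radial solution which stays bounded in $\dot H^1$ either
scatters or splits, continuously in time, into radiation and exactly one
modulated copy of $W$. The main step is the construction of a bounded, scale
invariant Lyapunov functional. It combines a third order virial identity, a
Morawetz term which acts only at large amplitude, and a nonlinear
regularization which fixes the stationary solutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the focusing inhomogeneous Schr\"odinger equation
\begin{equation}\label{inls}
i\partial_tu+\Delta u+|x|^{-b}|u|^{2\sigma}u=0,\qquad (t,x)\in\R\times\R^3,
\end{equation}
where $0<b<2$ and $\sigma=2-b$. The set of radial solutions is preserved by
\begin{enumerate}
\item[(a)] the scaling $u\mapsto\lambda^{-1/2}u(\lambda^{-2}t,\lambda^{-1}x)$,
$\lambda>0$;
\item[(b)] time translations and phase rotations;
\item[(c)] the time reversal $u\mapsto\overline{u(-t,x)}$.
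\end{enumerate}
Radial data in $\dot H^1(\R^3)$ generate a solution on a maximal interval
$(T_-,T_+)$; Proposition \ref{P:cauchy} gives the statement for the exponents
that we treat. The energy
\[
E(u)=\frac12\int_{\R^3}|\nabla u|^2\,dx
-\frac1{2\sigma+2}\int_{\R^3}|x|^{-b}|u|^{2\sigma+2}\,dx
\]
is conserved and is not changed by the scaling, so \eqref{inls} is
energy-critical. The equation has the stationary solution
\[
W(x)=\Big(1+\frac{|x|^\sigma}{\sigma+1}\Big)^{-1/\sigma},
\]
called the ground state. The method of Kenig and Merle \cite{KM} shows that
$W$ is the first obstruction to scattering.

\begin{theorem}[\cite{CHL,CL}]\label{T:below}
Let $0<b<3/2$. A radial solution of \eqref{inls} with $E(u)<E(W)$ and
$\|\nabla u(0)\|_2<\|\nabla W\|_2$ is global and scatters.
\end{theorem}

For the cubic equation, $b=1$, Guzm\'an and Murphy \cite{GM} removed the radial
assumption. Solutions with $E(u)=E(W)$ were studied in \cite{LYZ}, after the
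work of Duyckaerts and Merle \cite{DM} on the case $b=0$.

At higher energies, the soliton resolution conjecture predicts that a solution
which is bounded in $\dot H^1$ becomes a sum of rescaled stationary solutions
and radiation. To our knowledge, this has not been proved for \eqref{inls} for
any $b\in(0,2)$. We prove it for radial solutions in two cases.

\begin{theorem}\label{T:main}
There is $b_0\in(1,2)$ with the following property. Let $b_0<b<2$ or $b=1$, and
let $u$ be a radial solution of \eqref{inls} such that
\[
\sup_{0\le t<T_+}\|\nabla u(t)\|_2<\infty .
\]
\begin{enumerate}
\item[\rm(a)] If $T_+=\infty$, there are $\varphi\in\dot H^1$,
$\iota\in\{0,1\}$, $\theta(t)\in\R$ and $0<\lambda(t)=o(\sqrt t)$ such that
\[
\lim_{t\to\infty}\Big\|u(t)-e^{it\Delta}\varphi
-\iota\,\frac{e^{i\theta(t)}}{\lambda(t)^{1/2}}
W\Big(\frac{\cdot}{\lambda(t)}\Big)\Big\|_{\dot H^1}=0 .
\]
\item[\rm(b)] If $T_+<\infty$, there are $u^*\in\dot H^1$, $\theta(t)\in\R$ and
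$0<\lambda(t)=o(\sqrt{T_+-t})$ such that
\[
\lim_{t\to T_+}\Big\|u(t)-u^*
-\frac{e^{i\theta(t)}}{\lambda(t)^{1/2}}
W\Big(\frac{\cdot}{\lambda(t)}\Big)\Big\|_{\dot H^1}=0 .
\]
\end{enumerate}
\end{theorem}

The number $b_0$ does not depend on the size of $u$. No additional decay or
regularity of the data is assumed. We also obtain the rigidity of compact
solutions at every energy.

\begin{corollary}\label{C:rigid}
Let $b$ be as in Theorem \ref{T:main}. A nonzero radial solution whose
trajectory on $(T_-,T_+)$ is precompact in $\dot H^1$ modulo scaling equals
$W$ up to scaling and phase rotation.
\end{corollary}

The result does not cover all exponents. The constant $b_0$ is effective, but
we have not computed it. Our proof does not apply to the remaining values of
$b$, to the quintic equation $b=0$, or to nonradial solutions.

Let us recall some related results. For the radial energy-critical wave
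equation, soliton resolution was proved by Duyckaerts, Kenig and Merle
\cite{DKM} in dimension three, and it is now known in all dimensions; see
Jendrej and Lawrie \cite{JL}. These proofs use finite speed of propagation.
For the energy-critical Schr\"odinger equation with $b=0$, Nakanishi and Roy
\cite{NR} treated radial solutions slightly above the ground state energy.
Ortoleva and Perelman \cite{OP} constructed solutions with one bubble of varying
scale in dimension three, and Jendrej \cite{Je} constructed two-bubble solutions
in high dimensions. For large solutions of subcritical equations in high
dimensions, Tao \cite{Ta} obtained a compact attractor, whose elements are not
known to be solitons. Kim, Kwon and Oh \cite{KKO} proved a resolution with at
most one soliton for the equivariant self-dual Chern--Simons--Schr\"odinger
equation, using self-duality.

In \cite{KM,DM}, a virial identity bounds the time integral of the distance to
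the stationary solutions, and the sign in that identity comes from the
assumption $E(u)\le E(W)$. We follow the same scheme with a functional whose
derivative has a sign at every energy. It has three parts.

The first part, written in the variable $s=\log|x|$, is modelled on the third
order conserved quantity of the one-dimensional cubic equation \cite{ZS}. Its
derivative is a square plus one error term, which is nonnegative if $\sigma=1$.
For other powers the error has no sign, and its bound grows with the amplitude.
The second part absorbs it when $\sigma$ is small. This is a Morawetz
functional \cite{LS} whose vector field points inward and is a small power of
the local mass. Weights built from the mass of the solution have been used, for
other purposes, in \cite{CKSTT,ZLL}. These two parts are not controlled by the
energy norm, so we evaluate them on a nonlinear resolvent of the solution, as in
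the Yosida approximation \cite{Br}. The third part accounts for what the
resolvent removes, by a positive commutator with a function of the generator of
dilations, in the spirit of Mourre \cite{Mo}.

Section \ref{S:pre} contains the Cauchy theory, the properties of the ground
state and a nonlinear Hardy inequality. In Section \ref{S:virial} we prove the
virial inequality at a fixed time. In Section \ref{S:lyap} we construct the
Lyapunov functional. Theorem \ref{T:main} and Corollary \ref{C:rigid} are proved
in Section \ref{S:proof}, and Proposition \ref{P:cauchy} in Appendix
\ref{S:app}.

\section{Preliminaries}\label{S:pre}

From now on $0<\sigma\le1$, $r=|x|$, and functions on $\R^3$ are radial, except
in Lemma \ref{L:kato}. The letter $C$ denotes absolute constants, which in
particular do not depend on $\sigma$. A constant $C_K$ may depend on $\sigma$
and on a bound $K$ for the energy norm.

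\subsection{The linear estimate and the Cauchy problem}
We use the fact that $|x|^{-1}$ is supersmooth with respect to $-\Delta$ on
$\R^3$.

\begin{lemma}[\cite{Ka,KY}]\label{L:kato}
If $i\partial_t\phi+\Delta\phi=F_1+F_2$ on $I\times\R^3$ and $t_0\in I$, then
\[
\|\phi\|_{L^\infty_tL^2_x}+\|r^{-1}\phi\|_{L^2_{t,x}}
\le C\big(\|\phi(t_0)\|_2+\|rF_1\|_{L^2_{t,x}}+\|F_2\|_{L^1_tL^2_x}\big).
\]
\end{lemma}

A \emph{solution} on $I$ is a function $u\in C(I;\dot H^1_{rad})$ which
satisfies \eqref{inls} in the sense of distributions. It is \emph{regular} if
$\partial_tu\in L^\infty(I;L^2)$ and $r^{-1}\partial_tu\in L^2(I\times\R^3)$.

\begin{proposition}\label{P:cauchy}
Every $u_0\in\dot H^1_{rad}$ generates a unique maximal solution $u$, and its
energy is constant. Every $t_0\in(T_-,T_+)$ has a neighborhood on which there
are regular solutions $u_j$ such that $\|\nabla(u_j(t)-u(t_0))\|_2\le1$ and
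$u_j(t)\to u(t)$ in $\dot H^1$ for each $t$.
\end{proposition}

\subsection{The logarithmic variable}
Write $u(t,x)=r^{-1/2}v(t,s)$ with $s=\log r$, and denote $\partial_s$ by a
prime. Then \eqref{inls} becomes
\begin{equation}\label{ef}
\partial_tv=ie^{-2s}N(v),\qquad N(v)=Lv+f(v),\quad
L=\partial_s^2-\tfrac14,\quad f(v)=|v|^{2\sigma}v .
\end{equation}
The function $f$ is $C^1$, and $df$ denotes its real differential. We equip
$H^1(\R)$ with the norm $\|v\|_{H^1}^2=\int(|v'|^2+\frac14|v|^2)\,ds$, so that
$\|v\|_\infty\le\|v\|_{H^1}$. Up to the factor $\sqrt{4\pi}$, the norms
$\|\nabla u\|_2$, $\|r^{-1}u\|_2$ and $\|u\|_2$ are equal to $\|v\|_{H^1}$,
$\|v\|_2$ and $\|e^sv\|_2$. Scaling acts by translation in $s$. We set
\[
d\mu=e^{-2s}ds,\qquad \|n\|_\mu=\|e^{-s}n\|_2 .
\]

To a function $z\in H^2(\R)$ we associate
\begin{gather*}
n=N(z),\qquad \rho=|z|^2,\qquad V=\rho^\sigma,\qquad J=\Im(\bar zz'),
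\qquad P=|J|/|z|,\\
H=|z'|^2-\frac\rho4+\frac{V\rho}{\sigma+1},\qquad
\mathcal E=|z'|^2+\rho+V\rho .
\end{gather*}
Quotients by $|z|$ or $\rho$ are defined to be zero where $z=0$. We have
$P\le|z'|$. The functions $H$ and $J$ vanish at $\pm\infty$, and
\begin{equation}\label{HJ}
H'=2\Re(\bar nz'),\qquad J'=\Im(\bar zn)=\Re(\bar n\,iz).
\end{equation}

\subsection{Properties of the ground state}
Let $Q(s)=e^{s/2}W(e^s)$. Every nonzero $z\in H^1$ with $N(z)=0$ has the form
$e^{i\theta}Q(\cdot-a)$. Indeed, $H=J=0$ by \eqref{HJ}. Since $H=0$, a zero of
$z$ would be a double zero, so $z$ has no zeros. Since $J=0$, its phase is
constant. At a maximum of $|z|$ we have $z'=0$ and $V=(\sigma+1)/4$, and we
conclude by uniqueness for the ordinary differential equation.

If $z_k\rightharpoonup z_*$ in $H^1$, then
\begin{equation}\label{split}
N(z_k)-N(z_*)-N(z_k-z_*)=f(z_k)-f(z_*)-f(z_k-z_*)\to0\quad\text{in }L^2,
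\end{equation}
because this expression tends to zero pointwise and is bounded by a multiple of
$|z_*|$. The next lemma is a standard case of concentration compactness
\cite{Li}.

\begin{lemma}\label{L:bubbles}
Let $z_k$ be bounded in $H^1$, and let $N(z_k)\to0$ in $L^2$. Along a
subsequence, there are an integer $\iota\ge0$, phases $\theta_j$ and points
$s_{j,k}$ with $s_{j+1,k}-s_{j,k}\to\infty$ such that
\[
z_k-\sum_{j=1}^{\iota}e^{i\theta_j}Q(\cdot-s_{j,k})\to0\quad\text{in }H^1 .
\]
\end{lemma}

\begin{proof}
If $\|z_k\|_\infty\to0$, pairing $N(z_k)$ with $z_k$ gives $z_k\to0$ in $H^1$.
Otherwise a sequence of translates has a nonzero weak limit. This limit solves
$N=0$, so it is a copy of $Q$. By \eqref{split}, subtracting it preserves the
hypotheses. It also lowers $\|z_k\|_{H^1}^2$ by $\|Q\|_{H^1}^2+o(1)$, so the
procedure stops after finitely many steps. The centers diverge from each other
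because each remainder tends weakly to zero around the previous centers.
\end{proof}

\subsection{A nonlinear Hardy inequality}
Let
\[
\mathcal A=\{s:|z'|\ge|z|\}\cup\{s:|z|\ge1\}.
\]
On the first set $H\ge\frac34|z'|^2+\frac12V\rho$, and on the second
$H\ge|z'|^2+\frac14V\rho$. Hence
\begin{equation}\label{pointwise}
\mathcal E\le8H\ \text{ on }\mathcal A,\qquad
\mathcal E\le3\rho\le3\ \text{ off }\mathcal A,\qquad
\mathcal E\le8H+5\ \text{ on }\R .
\end{equation}
The constants in the following lemma do not depend on the size of $z$.

\begin{lemma}\label{L:hardy}
Let $z\in H^2$ and $\|n\|_\mu<\infty$.
\begin{enumerate}
\item[\rm(a)] We have
$\displaystyle\|P\|_\mu^2+\int_{\mathcal A}\mathcal E\,d\mu\le C\|n\|_\mu^2$.
\item[\rm(b)] If $\rho'(s_0)=0$ and $V(s_0)\le\frac18$, then
$|z(s)|\le Ce^{s}\|n\|_\mu$ for all $s\ge s_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\delta>0$ put
\[
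R=\big(|H|+\rho/4+\delta\big)^{1/2},\qquad Y=(|H|+|J|)/R .
\]
Then $|z'|\le R$, $|z|\le2R$ and $Y\le3R$. By \eqref{HJ}, almost everywhere
\begin{equation}\label{RY}
|R'|\le\tfrac12R+|n|,\qquad Y'\le4|n|+Y|R'|/R\le\tfrac12Y+7|n| .
\end{equation}
Since $z$ and $z'$ are bounded, \eqref{HJ} also gives $Y=O(e^s)$ as
$s\to-\infty$, for fixed $\delta$. Therefore
\begin{equation}\label{Ybound}
Y(s)\le7\,U(s),\qquad U(s):=\int_{-\infty}^se^{(s-\tau)/2}|n(\tau)|\,d\tau .
\end{equation}
The inequalities of Young and Cauchy--Schwarz give $\|U\|_\mu\le2\|n\|_\mu$ and
$U(s)\le e^s\|n\|_\mu$. We now let $\delta\to0$, with $Y=0$ where $R=0$.

On $\mathcal A$ we have $R^2\le3H$ by \eqref{pointwise}. Thus $R\le3Y$ and
$P^2\le\mathcal E\le24Y^2$ there. Off $\mathcal A$ we have $R^2\le3\rho$, and
thus $P^2\le3Y^2$. Together with \eqref{Ybound}, this proves (a).

For (b) we claim that $R(s_0)\le CY(s_0)$. We know this if $s_0\in\mathcal A$.
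Otherwise $z(s_0)\ne0$, and $\rho'(s_0)=0$ gives $|z'|=P$ at $s_0$. At this
point $\rho/8\le|z'|^2-H$, so
\[
R^2\le3|H|+2P^2\le3YR+6Y^2,
\]
and the claim follows. Integrating the first inequality in \eqref{RY} from
$s_0$, we obtain $R(s)\le CU(s)$ for $s\ge s_0$.
\end{proof}

\section{The virial inequality}\label{S:virial}

Let $\kappa(s)=c(\cosh s)^{-5}$, with $\int\kappa=1$. Fix a smooth function
$\beta$ on $[0,\infty)$ such that $0\le\beta(a)\le a$, $\beta(a)=0$ for
$a\le2$, and $\beta(a)=a$ for $a\ge3$. Put
\[
q=4\sigma,\qquad
\Theta(a)=\begin{cases}\beta(a^q)&\text{if }\sigma<1,\\
0&\text{if }\sigma=1,\end{cases}\qquad
m=\kappa*\rho,\qquad\chi=\Theta(m).
\]
The function $\chi$ is smooth, and it has compact support because $m$ vanishes
at infinity. Define
\begin{equation}\label{M}
\mathcal M(z)=\int_\R\Big[\Im(\bar z'z'')
+\Big(\frac14-\frac{2\sigma+1}{\sigma+1}\,V-\chi\Big)J\Big]ds .
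\end{equation}
Since $VJ=\Im(\overline{f(z)}z')$, this is a $C^1$ functional on $H^2$.

\subsection{The differential of $\mathcal M$}

\begin{lemma}\label{L:diff}
For $z\in H^3$ and $\zeta\in H^2$,
\[
d\mathcal M(z)[i\zeta]=\Re\int\bar\zeta\,(2n'+Z)\,ds,
\]
where $Z=Z_1+Z_2+Z_3$ and
\[
Z_1=4\sigma V\frac J\rho\,iz,\qquad Z_2=2\chi z'+\chi'z,\qquad
Z_3=2\big(\kappa*(\Theta'(m)J)\big)\,iz .
\]
\end{lemma}

\begin{proof}
In the direction $i\zeta$, the variation of $\rho$ is $-2\Re(\bar\zeta\,iz)$,
and that of $\int\Im(\bar z'z'')$ is $2\Re\int\bar\zeta z'''$. For a frozen
real coefficient $X$, the variation of $\int XJ$ is
$-\Re\int\bar\zeta(2Xz'+X'z)$. Since $\kappa$ is even, the term $-\int\chi J$
gives $Z_2+Z_3$.

Let $\alpha=\frac{2\sigma+1}{\sigma+1}$. Where $z\ne0$, write
$z'=(a+i\vartheta)z$ with $a,\vartheta$ real, so that $\vartheta=J/\rho$ and
$V'=2\sigma aV$. The other terms of \eqref{M} give
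\[
2z'''-\tfrac12z'+\alpha\big(2Vz'+V'z+2\sigma V\vartheta\,iz\big)
=2Lz'+2(2\sigma+1)V(a+i\vartheta)z .
\]
On the other hand, $2n'=2Lz'+2V\big((2\sigma+1)a+i\vartheta\big)z$. The
difference is $Z_1$. The zeros of $z$ contribute nothing to the terms containing
$V$, because $df(0)=0$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{P:virial}
There is $\sigma_0>0$ such that the following holds if $0<\sigma<\sigma_0$ or
$\sigma=1$. Let $z\in H^2$, $\|z\|_{H^1}\le2K$ and $\|n\|_\mu<\infty$. Then
\[
\|Z\|_\mu\le C_K\|n\|_\mu,\qquad \Re\int\bar nZ\,d\mu\ge-\|n\|_\mu^2 .
\]
\end{proposition}

\begin{proof}
We have $|Z_1|=4\sigma VP$, so $\|Z_1\|_\mu\le C_K\|n\|_\mu$ by Lemma
\ref{L:hardy}. If $\sigma=1$, then $Z=Z_1=4J\,iz$. Both $J$ and $J'$ belong to
$L^2(\mu)$, and
\[
\Re\int\bar nZ\,d\mu=4\int JJ'\,d\mu=4\|J\|_\mu^2\ge0 .
\]

Now let $\sigma\le1/20$ and $z\ne0$. Put
\[
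\Omega=\{m^q\ge2\},\qquad G=\int\chi\mathcal E\,d\mu,\qquad
\Sigma=G+\|n\|_\mu^2<\infty .
\]

\noindent{\bf Step 1: Properties of the weights.}
We have $|m'|\le5m$ and $|m''|+|m'''|\le Cm$. Each derivative of
$\beta(e^{q\log m})$ contains at least one factor $q$. Therefore
\begin{equation}\label{chi}
\chi\le m^q\mathbf 1_\Omega,\qquad m^q\le3+\chi,\qquad
m|\Theta'(m)|+\sum_{j=1}^3|\chi^{(j)}|\le C\sigma\,m^q\mathbf 1_\Omega .
\end{equation}
Moreover, for every interval $I$ of length one,
\begin{equation}\label{localmass}
\int_I\rho\,ds\le C\inf_Im .
\end{equation}
Everywhere $m\le1+\kappa*(\rho\mathbf 1_{\mathcal A})$, and on $\Omega$ we have
$m\ge2^{1/q}\ge2$. Hence, on $\Omega$,
\[
m^q\le2^{1-1/q}\,m\le C\sigma\,\kappa*(\rho\mathbf 1_{\mathcal A}).
\]
Convolution with $\kappa$ is bounded on $L^1(\mu)$ and on $L^2(\mu)$. Thus Lemma
\ref{L:hardy} and \eqref{pointwise} give
\begin{equation}\label{Omega}
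\int_\Omega m^q\,d\mu\le C\sigma\|n\|_\mu^2,\qquad
\int_\Omega\mathcal E\,d\mu\le C\|n\|_\mu^2 .
\end{equation}
Using $m^q\le3+\chi$, we deduce that
\begin{equation}\label{Sigma}
\int_\Omega m^q\mathcal E\,d\mu+\int m^qP^2\,d\mu\le C\Sigma .
\end{equation}
We also have $|Z_2|^2\le C_K\mathcal E\mathbf 1_\Omega$ and
$|Z_3|\le C_K\,\kappa*P$. This proves the bound on $\|Z\|_\mu$.

\medskip\noindent{\bf Step 2: The term $Z_2$.}
We use \eqref{HJ} and the identity
$\Re(\bar nz)=\frac12\rho''-|z'|^2+(V-\frac14)\rho$. Integration by parts gives
\begin{align*}
\Re\int\bar nZ_2\,d\mu=\int\Big[(2\chi-\chi')H
&+\chi'\big((V-\tfrac14)\rho-|z'|^2\big)\\
&+\tfrac12(\chi'''-4\chi''+4\chi')\rho\Big]d\mu .
\end{align*}
By \eqref{pointwise}, $2\chi H\ge\frac14\chi\mathcal E-\frac54\chi$. It follows
from \eqref{chi}, \eqref{Omega} and \eqref{Sigma} that
\begin{equation}\label{Z2}
\Re\int\bar nZ_2\,d\mu\ge\tfrac14G-C\sigma\Sigma .
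\end{equation}

\noindent{\bf Step 3: The term $Z_3$.}
By \eqref{HJ},
$\Re\int\bar nZ_3\,d\mu=2\int\big(\kappa*(\Theta'(m)J)\big)J'\,d\mu$. We
integrate by parts and use $|\kappa'|\le5\kappa$ to get
\[
\Big|\Re\int\bar nZ_3\,d\mu\Big|\le C\sigma\iint
\kappa(s-\tau)\,m(s)^{q-1}|J(s)|\,|J(\tau)|\,e^{-2\tau}\,ds\,d\tau .
\]
Since $|J|=|z|P$,
\[
2e^{-2\tau}|J(s)|\,|J(\tau)|\le
e^{-2s}P(s)^2\rho(\tau)+e^{2s-4\tau}P(\tau)^2\rho(s).
\]
The first term contributes $\int m^qP^2d\mu$ to the double integral. For the
second, note that $m(s)^q\le e^{|s-\tau|}m(\tau)^q$, because $5q\le1$. By
\eqref{localmass},
\[
\int\kappa(s-\tau)e^{2(s-\tau)}m(s)^{q-1}\rho(s)\,ds
\le Cm(\tau)^q\int e^{-2|s-\tau|}\frac{\rho(s)}{m(s)}\,ds\le Cm(\tau)^q .
\]
Hence \eqref{Sigma} yields
\begin{equation}\label{Z3}
\Big|\Re\int\bar nZ_3\,d\mu\Big|\le C\sigma\Sigma .
\end{equation}

\noindent{\bf Step 4: The term $Z_1$.}
We claim that on every interval $I$ of length one,
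\begin{equation}\label{unit}
\int_IV^2P^2\,ds\le C\int_I\big((1+\chi)P^2+|n|^2\big)\,ds .
\end{equation}
Let $\rho_*=\sup_I\rho$, $M=\int_I\rho$ and $B=\int_I|z''|^2$, and let $A\ge1$
be a large absolute constant. If $\rho_*\le A(1+M^2)$, then on $I$
\[
V^2\le A(1+M^{q})\le CA(1+\chi)
\]
by \eqref{localmass} and \eqref{chi}, and \eqref{unit} follows.

Suppose that $\rho_*>A(1+M^2)$. The Gagliardo--Nirenberg inequalities on $I$
read
\[
\rho_*\le C(M+M^{3/4}B^{1/4}),\qquad \int_I|z'|^2\le C(M+M^{1/2}B^{1/2}).
\]
Since $M\le\rho_*/A$, the first one gives $\rho_*^4\le CM^3B$ if $A$ is large.
Since $M^2\le\rho_*/A$, we obtain $\rho_*^2M\le CA^{-2}B$. Now $\rho_*\ge1$ and
$V^2\le\rho_*$, so for large $A$
\[
\int_I|z''-n|^2\le\int_I(\tfrac14+V)^2\rho\le C\rho_*M\le\tfrac14B .
\]
Thus $B\le4\int_I|n|^2$. Finally,
\[
\int_IV^2P^2\le C\rho_*(M+M^{1/2}B^{1/2})\le CB,
\]
which proves \eqref{unit}.

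We multiply \eqref{unit} on $I=[j,j+1]$ by $e^{-2j}$ and sum over
$j\in\mathbb Z$. This gives $\|VP\|_\mu^2\le C\Sigma$, and hence
\begin{equation}\label{Z1}
\Big|\Re\int\bar nZ_1\,d\mu\Big|\le4\sigma\|n\|_\mu\|VP\|_\mu\le C\sigma\Sigma .
\end{equation}

Adding \eqref{Z2}, \eqref{Z3} and \eqref{Z1}, we find
\[
\Re\int\bar nZ\,d\mu\ge(\tfrac14-C\sigma)G-C\sigma\|n\|_\mu^2 .
\]
It remains to choose $\sigma_0\le1/20$ with $C\sigma_0\le\frac14$.
\end{proof}

We set $b_0=2-\sigma_0$. In the next two sections, $\sigma<\sigma_0$ or
$\sigma=1$.

\section{A bounded Lyapunov functional}\label{S:lyap}

\subsection{The nonlinear resolvent}
Fix $K\ge1$, and let $B_K$ be the closed ball of radius $K$ in $H^1(\R)$. For
small $\eps>0$ let
\[
\mathcal R=(1-\eps L)^{-1}=p(D)^{-1},\qquad
p(\nu)=1+\eps(\nu^2+\tfrac14),\quad D=-i\partial_s .
\]
This is the convolution with a positive kernel. Its norm is at most $1$ on $L^2$
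and $H^1$, and at most $2$ on $L^2(e^{\pm2s}ds)$.

Let $v\in B_K$, and let $\eps$ be small in terms of $K$ and $\sigma$. The map
$z\mapsto\mathcal R(v+\eps f(z))$ is a contraction of $B_{2K}$ for the $L^2$
distance, in which $B_{2K}$ is complete. From now on $z$ denotes its fixed
point. Thus $z\in H^3$ and
\begin{equation}\label{res}
v=z+w,\qquad w=-\eps n,\qquad n=N(z).
\end{equation}
The map $v\mapsto z$ is Lipschitz from the $L^2$ distance to $H^2$, and it
commutes with translations and phase rotations. If $N(v)=0$, then $z=v$. From
$w=(1-\mathcal R)v-\eps\mathcal Rf(z)$ we get $\|w\|_2\le C_K\eps^{1/2}$. Since
$\|w\|_{H^1}\le3K$, it follows that
\begin{equation}\label{winfty}
\|w\|_\infty\le C_K\eps^{1/4}.
\end{equation}

With $\langle a_1,a_2\rangle=\int a_1\bar a_2\,ds$, define
\[
\mathcal B(w)=\eps^{-1/2}\big\langle w,(D^2+\tfrac14)\arctan(\sqrt\eps D)\,w
\big\rangle,\qquad
\mathcal F(v)=\mathcal M(z)+100\,\mathcal B(w).
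\]
The functional $\mathcal F$ is bounded and continuous on $B_K$. It is invariant
under translations and phase rotations, and it vanishes on the solutions of
$N(v)=0$. For a solution $v(t)$ of \eqref{ef} we also define the distribution
\[
S=ie^{2s}\partial_tw+Lw .
\]

\begin{proposition}\label{P:lyap}
For every $K\ge1$ there are $\eps>0$ and $c>0$ such that every solution with
$\|v(t)\|_{H^1}\le K-1$ on $[t_1,t_2]$ satisfies
\begin{equation}\label{lyap}
c\int_{t_1}^{t_2}\Big(\|n\|_\mu^2+\|e^s\partial_tz\|_2^2
+\|e^{-s}S\|_{H^1}^2\Big)dt\le\mathcal F(v(t_2))-\mathcal F(v(t_1)).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{P:lyap}}
Both sides of \eqref{lyap} are additive in the time interval. Along the
approximations of Proposition \ref{P:cauchy}, the right side converges. The
functions $n$, $\partial_tz$ and $S$ converge as distributions, so the left side
is lower semicontinuous. It is therefore enough to treat regular solutions with
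values in $B_K$. Below, $C_K$ does not depend on $\eps$, and $o(1)$ denotes
quantities which depend only on $K,\sigma,\eps$ and tend to zero with $\eps$.

\medskip\noindent{\bf Step 1: Regularity.}
For a regular solution, $\partial_tv\in L^2_tL^2_s$, and
$\|N(v)\|_\mu=\|e^s\partial_tv\|_2$ is bounded. The first property gives
$z\in H^1_tH^2_s$.

Suppose that $a,a_0\in L^2$ are nonnegative and
$a\le a_0+C_K\eps\mathcal Ra$. Iterating this inequality gives
$\|e^{\pm s}a\|_2\le2\|e^{\pm s}a_0\|_2$. We apply this remark to the identities
\begin{equation}\label{ident}
\partial_tz=\mathcal R\big(\partial_tv+\eps\,df(z)\partial_tz\big),\qquad
N(v)=p(D)n+\phi,
\end{equation}
where $\phi=f(v)-f(z)$ satisfies $|\phi|\le C_K\eps|n|$. It shows that
$e^s\partial_tz$ and $e^{-s}n$ are bounded in $L^2$. The second identity then
shows that $y:=e^{-s}n$ is bounded in $H^2$. Put
\[
\mathcal D=\|y\|_2^2+\eps\|y'\|_2^2=\int(1+\xi^2)|\hat y(\nu)|^2\,d\nu,\qquad
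\xi=\sqrt\eps\,\nu,
\]
where the Fourier transform is unitary.

\medskip\noindent{\bf Step 2: The equations for $z$ and $w$.}
Define $g\in L^2(\mu)$ by
\begin{equation}\label{zeq}
\partial_tz=ie^{-2s}(n+g).
\end{equation}
Subtracting this from \eqref{ef} and using \eqref{ident}, we obtain
\begin{equation}\label{weq}
\partial_tw=ie^{-2s}(Lw+\phi-g),\qquad\text{that is,}\qquad S=g-\phi .
\end{equation}
Since $e^{\pm s}p(D)e^{\mp s}=p(D\pm i)$, the identities \eqref{ident} give
\[
p(D+i)(y+e^{-s}g)=p(D-i)y+e^{-s}h,\qquad
h=\phi-i\eps e^{2s}df(z)\partial_tz .
\]
Here $|h|\le C_K\eps(|n|+|g|)$ and $p(\nu-i)-p(\nu+i)=-4i\eps\nu$. Hence
$e^{-s}g=g_0+g_1$, with
\[
g_0=-4\eps\,p(D+i)^{-1}y',\qquad g_1=p(D+i)^{-1}(e^{-s}h).
\]
For small $\eps$ we have $|p(\nu+i)|\ge\frac12(1+\xi^2)$. Absorbing the term
$C_K\eps\|g\|_\mu$, we find
\begin{equation}\label{gbound}
\begin{gathered}
\|g_0\|_2\le8\eps\|y'\|_2,\qquad \|g_0\|_{H^1}\le C\|y\|_2,\\
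\|g\|_\mu\le C_K\sqrt{\eps\mathcal D},\qquad
\|(1+\eps D^2)g_1\|_2\le C_K\eps\sqrt{\mathcal D}.
\end{gathered}
\end{equation}

Next we claim that
\begin{equation}\label{phibound}
\|e^{-s}\phi\|_{H^1}\le o(1)\sqrt{\mathcal D}.
\end{equation}
We have $\phi'=df(v)w'+(df(v)-df(z))z'$, and
$\|w\|_\mu+\|w'\|_\mu\le C\sqrt{\eps\mathcal D}$. So only the last term needs an
argument. The inequality
\[
|df(v)-df(z)|\,|z|\le C_K|w|
\]
follows from the mean value theorem if $|w|\le|z|/2$, and from the boundedness
of $df$ on bounded sets otherwise. It takes care of the complement of
$\mathcal A$, where $|z'|<|z|$. On $\mathcal A$ we use Lemma \ref{L:hardy} (a),
together with $\|df(v)-df(z)\|_\infty\le o(1)$, which follows from
\eqref{winfty}. This proves \eqref{phibound}.

By \eqref{zeq}--\eqref{phibound}, the integrand in \eqref{lyap} is at most
$C_K\mathcal D$. It remains to prove that
$\frac d{dt}\mathcal F(v)\ge\frac14\mathcal D$.

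\medskip\noindent{\bf Step 3: The derivative of $\mathcal M(z)$.}
We have $e^{-s}n'=y'+y$. Lemma \ref{L:diff} and \eqref{zeq} give
\[
\frac d{dt}\mathcal M(z)=\Re\big\langle y+g_0+g_1,\ 2y'+2y+e^{-s}Z\big\rangle .
\]
By Proposition \ref{P:virial}, the contribution of $y$ in the first argument is
at least $\|y\|_2^2$. By \eqref{gbound},
$2|\langle g_0,y'\rangle|\le16\eps\|y'\|_2^2$. By \eqref{gbound} and the bound
on $\|Z\|_\mu$, all the other terms are at most $C_K\sqrt\eps\,\mathcal D$ in
absolute value. Thus
\begin{equation}\label{dM}
\frac d{dt}\mathcal M(z)\ge\int(1-16\xi^2)|\hat y|^2\,d\nu-o(1)\mathcal D .
\end{equation}

\noindent{\bf Step 4: The derivative of $\mathcal B(w)$.}
Let $\mathcal T=(D^2+\frac14)\arctan(\sqrt\eps D)$. Its symbol is analytic in a
neighborhood of the strip $|\Im\nu|\le1$ and has quadratic growth in this strip.
Therefore
\[
e^{-s}\mathcal Tw=-\eps\,\ell(D)\gamma(D)y,\qquad
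\ell(\nu)=(\nu-i)^2+\tfrac14,\quad \gamma(\nu)=\arctan(\xi-i\sqrt\eps).
\]
By Step 1, this function is bounded and weakly continuous in time with values in
$L^2$, and $e^s\partial_tw\in L^\infty_tL^2_s$. For two times $t,t'$ we have
\[
\mathcal B(w(t))-\mathcal B(w(t'))=\eps^{-1/2}\Re\big\langle
e^s(w(t)-w(t')),\ e^{-s}\mathcal T(w(t)+w(t'))\big\rangle .
\]
Hence $\mathcal B(w)$ is Lipschitz in time. Since $e^{-s}Lw=\eps\ell(D)y$,
equation \eqref{weq} gives, for almost every $t$,
\[
\frac d{dt}\mathcal B(w)=2\sqrt\eps\,\Im\big\langle
\eps\ell(D)y-g_0-g_1+e^{-s}\phi,\ \ell(D)\gamma(D)y\big\rangle .
\]
The symbol $\gamma$ is bounded uniformly in $\eps$. The contribution of $g_1$ is
at most
\[
C\eps^{-1/2}\|(1+\eps D^2)g_1\|_2\|y\|_2\le C_K\sqrt\eps\,\mathcal D .
\]
That of $\phi$ is at most
$C\sqrt\eps\,\|e^{-s}\phi\|_{H^1}\|y\|_{H^1}\le o(1)\mathcal D$. The first two
terms add up to
\[
\int\Big[-2\eps^{-1/2}|\eps\ell|^2\,\Im\gamma
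+8\xi\,\Re\frac{\overline{\eps\ell\gamma}}{p(\nu+i)}\Big]|\hat y|^2\,d\nu .
\]
With $\langle\xi\rangle=(1+\xi^2)^{1/2}$, we have uniformly in $\nu$
\begin{gather*}
\eps\ell=\xi^2+O(\sqrt\eps\langle\xi\rangle),\qquad
p(\nu+i)=1+\xi^2+O(\sqrt\eps\langle\xi\rangle),\\
\gamma=\arctan\xi-\frac{i\sqrt\eps}{1+\xi^2}+O(\eps\langle\xi\rangle^{-3}).
\end{gather*}
So the bracket equals
\[
\frac{2\xi^4+8\xi^3\arctan\xi}{1+\xi^2}+O(\sqrt\eps\langle\xi\rangle^2).
\]
Since $\xi^3\arctan\xi\ge0$, we conclude that
\begin{equation}\label{dB}
\frac d{dt}\mathcal B(w)\ge\int\frac{2\xi^4}{1+\xi^2}|\hat y|^2\,d\nu
-o(1)\mathcal D .
\end{equation}

\noindent{\bf Step 5: Conclusion.}
The inequality
\[
1-16\xi^2+\frac{200\,\xi^4}{1+\xi^2}\ge\frac12(1+\xi^2)
\]
is equivalent to $1-32\xi^2+367\xi^4\ge0$, which holds for all $\xi$. By
\eqref{dM} and \eqref{dB},
$\frac d{dt}\mathcal F(v)\ge(\frac12-o(1))\mathcal D$. We fix $\eps$ so small
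that the right side is at least $\frac14\mathcal D$. \qed

\section{Soliton resolution and the rigidity result}\label{S:proof}

Let $u$ be as in Theorem \ref{T:main}, and write $T=T_+$. Take
$K=1+\sup_{0\le t<T}\|v(t)\|_{H^1}$, fix $\eps$ as in Proposition \ref{P:lyap},
and decompose $v=z+w$ as in \eqref{res}. Since $\mathcal F$ is bounded,
\begin{equation}\label{finite}
\int_0^T\Big(\|n\|_\mu^2+\|e^s\partial_tz\|_2^2+\|e^{-s}S\|_{H^1}^2\Big)dt
<\infty .
\end{equation}

\subsection{The radiation}
The function $\widetilde w=r^{-1/2}w$ belongs to $C([0,T);\dot H^1)$ and solves
\[
i\partial_t\widetilde w+\Delta\widetilde w=\widetilde S:=r^{-5/2}S,\qquad
\|\widetilde S\|_{L^2(\R^3)}+\|r\nabla\widetilde S\|_{L^2(\R^3)}
\le C\|e^{-s}S\|_{H^1}.
\]
The equation holds across the origin, because $C_c^\infty(\R^3\setminus\{0\})$
is dense in $H^1(\R^3)$. We apply Lemma \ref{L:kato} to the gradient of the
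Duhamel term. By \eqref{finite}, $e^{-it\Delta}\widetilde w(t)$ has a limit
$\varphi$ in $\dot H^1$ as $t\to T$.

Suppose that $T=\infty$. Then $\|r^{-1}e^{it\Delta}\varphi\|_2\to0$. For
Schwartz functions this follows from the dispersive estimate, and in general
from Hardy's inequality and density. Hence $n(t)=-w(t)/\eps\to0$ in $L^2(\R)$.
In this case we put $z_*=0$.

Suppose that $T<\infty$. Then $w(t)$ converges in $H^1$ to some $w_*$. By
\eqref{finite}, $z(t)$ converges weakly in $H^1$ to some $z_*$, and
\begin{equation}\label{zstar}
\|e^s(z(t)-z_*)\|_2=o(\sqrt{T-t}).
\end{equation}
Passing to the limit in \eqref{res} gives $N(z_*)=-w_*/\eps$.

In both cases, using \eqref{split} in the second, we obtain
\begin{equation}\label{PS}
N(z(t)-z_*)\to0\quad\text{in }L^2\quad\text{as }t\to T .
\end{equation}

\subsection{Proof of Theorem \ref{T:main}}
By \eqref{PS} and Lemma \ref{L:bubbles}, every sequence $t_k\to T$ has a
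subsequence along which
\begin{equation}\label{dec}
z(t_k)=z_*+\sum_{j=1}^{\iota}e^{i\theta_j}Q(\cdot-s_{j,k})+o_{H^1}(1).
\end{equation}
Then $\|z(t_k)-z_*\|_{H^1}^2\to\iota\|Q\|_{H^1}^2$. The function
$\|z(t)-z_*\|_{H^1}^2$ is bounded and continuous, so its limit points as
$t\to T$ form an interval. Therefore $\iota$ does not depend on the sequence.

\medskip\noindent{\bf Step 1: The scales.}
Let $d(t)=t$ if $T=\infty$, and $d(t)=T-t$ otherwise. We claim that in
\eqref{dec}
\begin{equation}\label{scales}
e^{s_{j,k}}=o\big(d(t_k)^{1/2}\big).
\end{equation}
On $[s_{j,k},s_{j,k}+1]$, the function $|z(t_k)-z_*|$ is bounded below by a
positive constant for large $k$. If $T<\infty$, the claim follows from
\eqref{zstar}. If $T=\infty$, we may assume that $s_{j,k}\to+\infty$. For fixed
$t'$, the function $z(t')$ then tends to zero on these intervals. So for large
$k$,
\[
e^{s_{j,k}}\le C_K\|e^s(z(t_k)-z(t'))\|_2\le C_K\sqrt{t_k}\,
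\Big(\int_{t'}^\infty\|e^s\partial_tz\|_2^2\,dt\Big)^{1/2}.
\]
Letting $t'\to\infty$ proves \eqref{scales}.

\medskip\noindent{\bf Step 2: There is at most one bubble.}
The function $1/d(t)$ is not integrable near $T$. By \eqref{finite}, we can
choose $t_k\to T$ such that
\begin{equation}\label{goodtimes}
d(t_k)\|n(t_k)\|_\mu^2\to0 .
\end{equation}
Suppose that $\iota\ge2$. The function $z_*$ tends to zero uniformly on
$[s_{1,k},s_{2,k}]$, since either $z_*=0$ or $s_{2,k}\to-\infty$. By
\eqref{dec}, the minimum of $|z(t_k)|$ on this interval tends to zero, while the
values at its ends tend to $Q(0)$. For large $k$ the minimum is thus attained at
an interior point, to which Lemma \ref{L:hardy} (b) applies. We get
\[
\tfrac12Q(0)\le|z(t_k,s_{2,k})|\le Ce^{s_{2,k}}\|n(t_k)\|_\mu .
\]
This contradicts \eqref{scales} and \eqref{goodtimes}. Hence $\iota\le1$.

\medskip\noindent{\bf Step 3: End of the proof.}
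Since the sequence in \eqref{dec} is arbitrary, there are $\theta(t)$ and
$\lambda(t)$ such that
\[
z(t)-z_*-\iota\,e^{i\theta(t)}Q(\cdot-\log\lambda(t))\to0\quad\text{in }H^1,
\]
and $\lambda(t)=o(d(t)^{1/2})$ by \eqref{scales}. Adding $w(t)$ gives (a). If
$T<\infty$, put $u^*=r^{-1/2}(z_*+w_*)$. If we had $\iota=0$, then $u(t)$ would
converge to $u^*$ in $\dot H^1$, and Proposition \ref{P:cauchy} would extend $u$
beyond $T$. So $\iota=1$, which gives (b). \qed

\subsection{Proof of Corollary \ref{C:rigid}}
Choose $K$ so that $\|v(t)\|_{H^1}\le K-1$ on $(T_-,T_+)$. The trajectories of
$v$ and $w$ are precompact in $H^1$ modulo translations. If $T_+=\infty$, we
have seen that $\|w(t)\|_2\to0$, so compactness gives $w(t)\to0$ in $H^1$ and
$\varphi=0$. If $T_+<\infty$, then $\lambda(t)\to0$, and compactness forces
$u^*=0$. Thus $v(t)$ tends to $0$ or to $Q$, modulo translations and phase
rotations, as $t\to T_+$. By time reversal, the same holds as $t\to T_-$. Hence
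$\mathcal F(v(t))\to0$ at both ends, and \eqref{lyap} gives $n\equiv0$.
Therefore $v=z$ is a stationary solution. Being nonzero, it is a copy of $Q$.
\qed

\appendix

\section{The Cauchy problem}\label{S:app}

We prove Proposition \ref{P:cauchy}. Write $F(u)=r^{-b}|u|^{2\sigma}u$. Let
$v_0$ correspond to $u_0$, and let $\mathbb B_\delta$ be the set of $u$ with
$\|v-v_0\|_{H^1}\le\delta$. Outside some compact annulus $\mathcal C$ we have
$|v_0|\le\delta$. Hence, for $u,\tilde u\in\mathbb B_\delta$,
\begin{equation}\label{lip}
|F(u)-F(\tilde u)|\le\big(3(2\delta)^{2\sigma}r^{-2}
+C_0\mathbf 1_{\mathcal C}\big)|u-\tilde u| ,
\end{equation}
where $C_0$ depends on $u_0$ and $\delta$. We fix $\delta$ small, depending on
$\sigma$.

\medskip\noindent{\bf Step 1: Uniqueness and regularity.}
Let $u,\tilde u$ be weakly continuous with values in $\mathbb B_\delta$. Assume
that $u$ satisfies \eqref{inls}, and that $\tilde u$ satisfies it with a right
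side $F_0\in L^1_tL^2_x$. By Hardy's inequality,
$r^{-1}(u-\tilde u)\in L^\infty_tL^2_x$. On a time interval whose length depends
only on $C_0$ and $\mathcal C$, Lemma \ref{L:kato} and \eqref{lip} give
\[
\|u-\tilde u\|_{L^\infty_tL^2_x}+\|r^{-1}(u-\tilde u)\|_{L^2_{t,x}}
\le C\big(\|u(0)-\tilde u(0)\|_2+\|F_0\|_{L^1_tL^2_x}\big).
\]
This proves uniqueness in this class. Suppose that
$u(0)\in C_c^\infty(\R^3\setminus\{0\})$. Taking $\tilde u\equiv u(0)$ gives
$\|u(h)-u(0)\|_2=O(|h|)$. Taking next $\tilde u=u(\cdot+h)$ shows that $u$ is
regular.

\medskip\noindent{\bf Step 2: Limits of approximate solutions.}
Let $0\le\omega_j\le1$ be smooth radial functions which tend to $1$ away from
the origin. Replace $F$ by $\omega_jF$ in \eqref{inls}, and let $E_j$ be the
corresponding energy. By \eqref{lip} and Hardy's inequality, for
$u,\tilde u\in\mathbb B_\delta$,
\begin{equation}\label{convex}
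E_j(u)-E_j(\tilde u)-E_j'(\tilde u)(u-\tilde u)\ge
\tfrac14\|\nabla(u-\tilde u)\|_2^2-C_0\|u-\tilde u\|_{L^2(\mathcal C)}^2 .
\end{equation}
For fixed $\tilde u$, we have $E_j(\tilde u)\to E(\tilde u)$, and
$E_j'(\tilde u)\to E'(\tilde u)$ in $\dot H^{-1}$.

Let $u_j$ be solutions of the modified equations with $u_j(0)\to u_0$ in
$\dot H^1$. Assume that $u_j$ conserves $E_j$, and that it can be continued as
long as it stays in $\mathbb B_{\delta/2}$. While it stays there,
$\partial_tu_j$ is uniformly bounded in $\dot H^{-1}$. If the first exit times
$t_j$ tended to zero along a subsequence, we would have
$u_j(t_j)\rightharpoonup u_0$. By \eqref{convex} with $\tilde u=u_0$, the
convergence would be strong, which is impossible. So for large $j$, the $u_j$
stay in $\mathbb B_{\delta/2}$ on a common interval $[-\tau,\tau]$.

By the Arzel\`a--Ascoli theorem, a subsequence converges weakly at each time to
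a weakly continuous function $u$ which satisfies \eqref{inls}. Taking
$\tilde u=u(t)$ in \eqref{convex} gives
\begin{equation}\label{lsc}
E(u(t))+\tfrac14\limsup_{j\to\infty}\|\nabla(u_j(t)-u(t))\|_2^2\le E(u_0).
\end{equation}
This bound, and \eqref{convex} for $E$ with $\tilde u=u_0$, show that $u$ is
strongly continuous at $t=0$.

\medskip\noindent{\bf Step 3: Conclusion.}
Choose radial $u_j(0)\in C_c^\infty(\R^3\setminus\{0\})$ converging to $u_0$.
First let each $\omega_j$ be compactly supported away from the origin. On
bounded sets of $H^1_{rad}(\R^3)$, the map $\omega_jF$ is bounded in $H^1$ and
Lipschitz for the $L^2$ distance. The usual contraction argument \cite{Ca} then
provides solutions $u_j$ as required in Step 2, and we obtain a limit $u$.

We can restart this construction from $u(t_1)$, for any $|t_1|<\tau$. The new
solution is strongly continuous at $t_1$, so by Step 1 it coincides with $u$
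near $t_1$. Hence $u$ is strongly continuous. By \eqref{lsc}, the continuous
function $E(u(t))$ has a local maximum at every point, and so it is constant.
This proves existence, uniqueness and conservation of energy.

Finally, take $\omega_j\equiv1$. A solution which stays in
$\mathbb B_{\delta/2}$ up to a finite time has a weak limit at that time. By
Step 1, it is continued by the solution issued from this limit. So Step 2
applies to the exact solutions with data $u_j(0)$. They are regular by Step 1,
and they converge strongly to $u$ at each time by \eqref{lsc}. Time translation
gives the same statement near every $t_0$. \qed

\end{document}
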